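\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\nd{\noindent}
\def\pf{\noindent{\bf Proof.}\ }
\def\hf{\hfill$\Box$\medskip}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathcal T}
\def\M{\mathcal M}
\def\SO{{\rm SO}(3)}
\def\sys{{\rm sys}}
\def\osc{{\rm osc}\,}
\def\dist{{\rm dist}}
\def\ep{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{exam}{Example}[section]

\begin{document}

\title{\bf Global deformation of conformal metrics with constant curvature one and finite conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\nd{\small{\bf Abstract:} We study how the moduli space of metrics of constant curvature one with conical angles $2\pi\alpha_1,\dots,2\pi\alpha_n$ on a closed surface depends on the angles. The hyperplanes on which a signed partial sum of the $\alpha_j$ is an integer divide the space of angles into convex faces. We prove that, in every genus and on every face, the topological type of the moduli space is constant. Each metric can be deformed to any other angles in its face, with a bi-Lipschitz constant independent of the metric, and the deformation respects reducibility. This includes the faces on which bubbling occurs. The proof rests on a new $L^1$ inequality for the Hessian of a function. Moreover, we identify some of these moduli spaces in every genus. For instance, the metrics of genus $\gamma\ge1$ with one conical point and a given area less than $4\pi$ form a space homeomorphic to $\M_{\gamma,1}$.}\\

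\nd{\bf Keywords.} conformal metric of constant curvature one, conical singularity, moduli space, character 1-form\\

\nd{\bf 2020 Mathematics Subject Classification.} Primary 32G15; secondary 53C21, 57M50

\section{Introduction}

Let $\Sigma$ be a compact Riemann surface of genus $\gamma$ and $P=\{p_1,\dots,p_n\}\subset\Sigma$. We always assume $n\geq1$ and $2\gamma-2+n>0$. Given $\alpha=(\alpha_1,\dots,\alpha_n)\in\R^n_{>0}$, a conformal metric $g$ on $\Sigma\setminus P$ {\it represents} the divisor $D=\sum_j(\alpha_j-1)P_j$ if, in a coordinate $z$ centered at $p_j$, it equals $|z|^{2\alpha_j-2}|dz|^2$ times a positive continuous function. If $g$ has curvature one, we call it a {\it spherical metric with angle vector $\alpha$}. Its area is then $2\pi(\chi(\Sigma)+\deg D)$, and it is the pullback of the round metric by a multi-valued {\it developing map} with monodromy in ${\rm PSU}(2)=\SO$. It is {\it reducible} if the monodromy fixes a point of the sphere, and {\it irreducible} otherwise.

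In curvature $0$ or $-1$ there is, up to scale, exactly one metric for each divisor allowed by the Gauss--Bonnet formula \cite{MO88,Tr86,Tr91}. So the metrics with given angles are parametrized by the Riemann moduli space $\M_{\gamma,n}$, whatever the angles are. In curvature one, Troyanov \cite{Tr91} proved existence when
\begin{equation}\label{tro}
0<\chi(\Sigma)+\deg D<2\min\{1,\alpha_1,\dots,\alpha_n\},
\end{equation}
and Luo--Tian \cite{LT92} proved uniqueness on the two-sphere when all $\alpha_j<1$. In general both existence and uniqueness fail. Sufficient conditions for existence were found by Bartolucci--De Marchis--Malchiodi \cite{BDM11} and Chen--Lin \cite{CL15}. The possible angles were determined by Mondello--Panov \cite{MP16,MP19} and Eremenko \cite{Er20}; for finiteness, see Tan \cite{Tan26}.

Chen--Wang--Wu--Xu \cite{CWWX} described the reducible metrics by their character 1-forms. They asked about the moduli of reducible metrics, and whether an irreducible metric survives a small change of its divisor \cite[Questions 2 and 4]{CWWX}. If the conformal structure is allowed to move, an irreducible metric does survive a small change of the angles; for the local theory see Luo \cite{Luo93}, Mondello--Panov \cite{MP23} and Mazzeo--Zhu \cite{MZ}. But the size of the permitted change depends on the metric, and spherical metrics degenerate in many ways. Hence the local theory does not compare the moduli spaces of two angle vectors, however close they are. These spaces can have many components \cite{MP19}. For tori with one conical point they were computed by Eremenko--Mondello--Panov \cite{EMP}, and their topology changes with the angle.

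In this paper we give a global deformation theorem, valid for all genera and all angles.\\

\nd{\bf Definition 1.1} Regard $\Sigma$ as an oriented surface without a fixed conformal structure. Let $\T$ be the set of spherical metrics on $(\Sigma,P)$ up to isotopy fixing $P$, and $\T(\alpha)$ the subset with angle vector $\alpha$. We give $\T$ the distance $d(g,g')=\inf\log K$, taken over $K$-bi-Lipschitz homeomorphisms isotopic to the identity relative to $P$. Let $\Gamma$ be the group of mapping classes fixing each $p_j$, orientation-reversing ones included. The {\it moduli space} $\M(\alpha)$ is the quotient of $\T(\alpha)$ by the orientation-preserving subgroup.\\

\nd{\bf Definition 1.2} A {\it wall} is a hyperplane
\[\{\alpha:\ \ep\cdot\alpha=m\},\qquad 0\ne\ep\in\{0,1,-1\}^n,\quad m\in\Z.\]
Two vectors belong to the same {\it face} if, for every wall, both lie on it or both lie strictly on the same side of it. The faces are relatively open convex polytopes of dimensions $0,\dots,n$, and they partition $\R^n_{>0}$. For a vector $v$ parallel to the face of $\alpha$, put
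\[\|v\|_\alpha=\max_{\ep\cdot\alpha\notin\Z}\ \frac{|\ep\cdot v|}{\dist(\ep\cdot\alpha,\Z)},\]
an empty maximum being $0$. Since $\ep\cdot v=0$ whenever $\ep\cdot\alpha\in\Z$, we have
\begin{equation}\label{norm}
|\ep\cdot v|\le\|v\|_\alpha\,|\ep\cdot\alpha+m|\qquad\text{for all }\ep\in\{0,1,-1\}^n,\ m\in\Z.
\end{equation}

\begin{thm}\label{thm:main}
Let $\alpha$ and $\alpha'$ belong to the same face. Then there is a homeomorphism $\Phi:\T(\alpha)\to\T(\alpha')$ with the following properties.

\nd{\bf (1)} $\Phi$ commutes with $\Gamma$. In particular, $\M(\alpha)$ and $\M(\alpha')$ are homeomorphic.

\nd{\bf (2)} $\Phi(g)$ is reducible if and only if $g$ is.

\nd{\bf (3)} For every $g\in\T(\alpha)$,
\[d\bigl(g,\Phi(g)\bigr)\le C\int_0^1\|\alpha'-\alpha\|_{(1-t)\alpha+t\alpha'}\,dt<\infty,\]
where $C$ depends only on a positive lower bound for the entries of $\alpha$ and $\alpha'$.

\nd Moreover, the angle map $\T\to\R^n_{>0}$ is a locally trivial fibration over each face.
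\end{thm}

\nd{\bf Remark 1.1.} The residues of a character 1-form add up to zero, so the angle vector of a reducible metric lies on a wall. The hyperplanes on which bubbling can occur \cite{CL15,MP19} are walls too. The theorem applies inside all of them, where $\T(\alpha)$ may be singular. The bubbling hyperplanes alone would not suffice (cf.\ Example \ref{exam}).\\

\nd{\bf Remark 1.2.} Part (3) is a global form of the openness asked for in \cite{CWWX}. If an irreducible metric represents $D$, then every angle vector in the same face is realized by an irreducible metric on a pointed Riemann surface at a controlled Teichm\"uller distance. When $\alpha'$ moves along a segment to within $\delta$ of the boundary of the face, the bi-Lipschitz constant grows at most like a power of $1/\delta$. A power is unavoidable, since the area may be of order $\delta$. We do not decide existence in a fixed conformal class.\\

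The uniformity in Theorem \ref{thm:main} comes from the next inequality. A {\it test function} is a smooth function on $\Sigma$ which is constant near each $p_j$. For a subsurface $\Omega$ put $\chi_D(\Omega)=\chi(\Omega)+\sum_{p_j\in\Omega}(\alpha_j-1)$. For a symmetric 2-tensor $T$, let $|T|$ be the sum of the absolute values of its eigenvalues.

\begin{thm}\label{thm:ineq}
For every spherical metric $g$ and every test function $\phi$,
\[2\pi\int_0^\infty\bigl|\chi_D(\{\phi>c\})-\chi_D(\{\phi<-c\})\bigr|\,dc\ \le\ 3\int_\Sigma|\nabla^2\phi+\phi\,g|\,dA.\]
\end{thm}

The method also identifies some of the moduli spaces. Let $\T_{\gamma,n}\cong\R^{6\gamma-6+2n}$ be the Teichm\"uller space.

\begin{thm}\label{thm:flat}
Let $\alpha^0\in\R^n_{>0}$ satisfy $\sum_j(\alpha^0_j-1)=2\gamma-2$, and assume that $\sum_{j\in I}\alpha_j^0\notin\Z$ for every nonempty proper subset $I$ of $\{1,\dots,n\}$. Suppose that $\sum_j(\alpha_j-1)>2\gamma-2$ and that $\alpha^0$ lies in the closure of the face of $\alpha$. Then $\T(\alpha)$ is $\Gamma$-equivariantly homeomorphic to $\T_{\gamma,n}$. Hence $\M(\alpha)\cong\M_{\gamma,n}$.
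\end{thm}

\begin{thm}\label{thm:one}
Let $n=1$ and $\gamma\ge1$. The $\Gamma$-equivariant homeomorphism type of $\T(\alpha)$ is constant on each open interval between consecutive odd integers. In the whole range \eqref{tro}, that is, for $2\gamma-1<\alpha<2\gamma+1$, it is that of $\T_{\gamma,1}$.
\end{thm}

\nd{\bf Remark 1.3.} For $\gamma=1$ the moduli spaces in Theorem \ref{thm:one} are known from \cite{EMP}, and their topology does change at each odd integer. We know of no earlier determination of a nonempty $\M(\alpha)$ in genus at least two. Related work includes the geometric decompositions of Tahar \cite{Ta22}, the moduli spaces of dihedral metrics of Lu--Xu \cite{LX}, and the resonance arrangement of Gendron--Tahar \cite{GT22}, which governs 1-forms with prescribed residues on the two-sphere.\\

\nd{\bf Remark 1.4.} The equation $\nabla^2\phi+\phi g=0$ is that of Obata \cite{Ob62}. Measuring deformations by Lipschitz constants follows Thurston \cite{Th}. The duality between variations of edge lengths and piecewise linear functions is familiar from the rigidity theory of polyhedra.\\

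The paper is arranged as follows. Section 2 sets up coordinates and vector fields on $\T$. In Section 3 we prove Theorem \ref{thm:ineq} and deduce by duality that the angles can be varied at a bounded Lipschitz cost. Section 4 treats the reducible metrics by means of character 1-forms. Theorem \ref{thm:main} is proved in Section 5, and Theorems \ref{thm:flat} and \ref{thm:one} in Section 6. The last section contains an example and some questions.

\section{Developing maps and local coordinates}

Let $S^2\subset\R^3$ be the unit sphere and $R(x,\vartheta)$ the rotation by $\vartheta$ about $x\in S^2$. We identify the Lie algebra of $\SO$ with $\R^3$. Put
\[X=\SO^{2\gamma}\times(S^2)^n\times\R^n,\qquad
\Pi(A,B,x,\alpha)=\prod_{k=1}^\gamma[A_k,B_k]\prod_{j=1}^nR(x_j,2\pi\alpha_j).\]
Fix standard generators of $\pi_1(\Sigma\setminus P)$. A metric $g$ with a developing map $f$ gives a point $z(g,f)\in\Pi^{-1}(I)$. It consists of the monodromy along the handles, the developed images $x_j$ of the $p_j$, and the angle vector.

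A {\it triangulation} of $g$ will consist of nondegenerate convex spherical triangles of diameter at most $1$, with vertex set $V\supset P$ and edge set $E$. If $\ell\in\R^E$ is near the vector of edge lengths, the triangles with sides $\ell_e$ glue to a metric $g_\ell$. We denote its angle at $q\in V$ by $2\pi\Theta_q(\ell)$. Map one triangle onto another by the central projection of the linear map which matches their vertices. These maps agree along common edges. So for $\ell,\ell'$ near the initial lengths,
\begin{equation}\label{lip}
d(g_\ell,g_{\ell'})\le C_0\max_e|\log\ell_e-\log\ell'_e|,
\end{equation}
where $C_0$ depends only on a lower bound for the angles of the triangles. By a theorem of Burago \cite{Bu05}, a compact Aleksandrov surface whose total angles are at least $2\pi a>0$ has arbitrarily fine triangulations, with any given finite set among the vertices, in which all angles are bounded below in terms of $a$ alone. We call such triangulations {\it good}.

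The following form of the Ehresmann--Thurston principle is known; compare \cite{Luo93,MP23}.

\begin{lem}\label{lem:chart}
The group $\SO$ acts locally freely near $z_0=z(g,f)$. If $Y\subset X$ is a small slice through $z_0$ transverse to the orbit, then $Y\cap\Pi^{-1}(I)$ parametrizes a neighborhood of $g$ in $\T$ homeomorphically, and $d(z,z')\le C|z-z'|$ there.
\end{lem}

\pf Triangulate $g$. Choose one lift of each $q\in V\setminus P$, and a point $y_q\in S^2$ near its developed image. For $z\in\Pi^{-1}(I)$ near $z_0$, extend the positions $x_j$ and $y_q$ equivariantly to all lifted vertices. This defines edge lengths $\ell(z,y)$, which extend smoothly to all $z\in X$ near $z_0$, and a developing map of $g_{\ell(z,y)}$. The angle at each vertex is close to the old one and is determined modulo $2\pi$ by the monodromy. Hence it is $2\pi\alpha_j(z)$ at $p_j$ and $2\pi$ elsewhere.

Conversely, let $h_k:(\Sigma,g)\to(\Sigma,g_k)$ have bi-Lipschitz constants tending to $1$. The angles converge, as one sees from the areas of small discs. By the Arzel\`a--Ascoli theorem, suitable developing maps satisfy $f_k\circ h_k\to f$ uniformly on each lifted triangle. For large $k$ we can therefore move $h_k(q)$ slightly so that it develops to $y_q$, and straighten the edges. Thus $(g_k,f_k)$ is the pair constructed from $z(g_k,f_k)$, for any choice of $y$.

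So $(g,f)\mapsto z(g,f)$ is an equivariant local homeomorphism. The action of $\SO$ on pairs is free, because an isometry isotopic to the identity is trivial when $2\gamma-2+n>0$. The lemma follows, with \eqref{lip} giving the estimate.\hf

Changes of these charts, and the elements of $\Gamma$, are restrictions of smooth maps. Let $Z\subset\T$ be locally closed. A {\it vector field on $Z$} is given in each chart by a smooth vector field on $Y$ whose value at each point of $Z$ is the velocity of a curve in $Z$ passing through that point. By Nagumo's invariance theorem (see \cite{Br70}), its local flow preserves $Z$. Its {\it speed} at $z$ is $\limsup_{t\to0}d(z,z(t))/|t|$, where $z(t)$ is such a curve. By Lemma \ref{lem:chart} the choice of the curve does not matter, and the $d$-length of a trajectory is at most the integral of the speed.

\begin{lem}\label{lem:patch}
Let $Z$ be $\Gamma$-invariant, and suppose a vector field is given near each point of $Z$. Then there is a $\Gamma$-invariant vector field on $Z$ which is everywhere a convex combination of translates of the given ones. If their speeds are bounded by a continuous invariant function, so is its speed. A trajectory can be continued as long as it stays in a compact subset of $Z/\Gamma$.
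\end{lem}

\pf The forgetful map $\T\to\T_{\gamma,n}$ is continuous, so $\Gamma$ acts properly discontinuously on $\T$. We may thus use an invariant smooth partition of unity. If the fields $\xi_k$ have flows $\Phi^k_t$, then $\sum_k\lambda_k\xi_k(z)$ is the velocity of the curve $\Phi^1_{\lambda_1t}\circ\dots\circ\Phi^m_{\lambda_mt}(z)$ in $Z$. This shows that the combination is a vector field on $Z$, and bounds its speed. By invariance, the local existence time is bounded below over a compact subset of $Z/\Gamma$.\hf

A {\it saddle connection} is a geodesic segment or loop meeting $P$ exactly at its ends. Let $\sys(g)$ be the least length of one. This is also the least length of an essential arc with ends in $P$, whenever either number is less than $\pi$. Hence $\min\{\sys,1\}$ changes at most by the factor $e^{d(g,g')}$. For curvature one the next lemma is in \cite[Section 6]{EMP}.

\begin{lem}\label{lem:compact}
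Fix $s,A>0$ and a compact subset of $\R^n_{>0}$. The conical metrics of constant curvature $\kappa\in[0,1]$ with angle vector in that subset, area at most $A$ and $\sys\ge s$ form a compact set modulo $\Gamma$.
\end{lem}

\pf We may take $s<1$. The open discs of radius $s/2$ about the $p_j$ are disjoint standard cones. Consider the shortest geodesic loops based at distance at least $s/4$ from $P$. If they are very short, their base points are at distance more than $s/3$ from $P$. At such a base point, the displacement function of the monodromy of the loop has a positive local minimum. This is impossible for a rotation of the sphere or the plane. So $\kappa=0$ and the monodromy is a translation. But then the set of these base points is open and closed, which is absurd. Thus the injectivity radius is bounded below away from $P$, and the area bound gives a diameter bound. Cheeger's compactness theorem now applies outside the standard cones.\hf

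\section{The Hessian of a function}

Let $\phi$ be a test function. Where $\nabla\phi\ne0$, put $\nu=\nabla\phi/|\nabla\phi|$ and let $\tau$ be a unit vector orthogonal to $\nu$. On the critical set let $\nu,\tau$ be any measurable orthonormal frame; recall that $\nabla^2\phi=0$ almost everywhere on that set. If the metric has constant curvature $\kappa$ and $c$ is a regular value, the Gauss--Bonnet formula reads
\begin{equation}\label{gb}
2\pi\chi_D(\{\phi>c\})=\kappa\,{\rm Area}(\{\phi>c\})-\int_{\phi=c}\frac{\nabla^2\phi(\tau,\tau)}{|\nabla\phi|}\,ds.
\end{equation}

\nd{\bf Proof of Theorem \ref{thm:ineq}}\quad Write
\[T=\nabla^2\phi+\phi g,\qquad N(c)=\chi_D(\{\phi>c\})-\chi_D(\{\phi<-c\}).\]
Let $\eta$ be a smooth even function on $\R$ which vanishes near $0$ and satisfies $|\eta|\le1$. Put
\[H(c)=\int_0^c\eta,\qquad\Psi(c)=cH(c),\qquad\psi=\Psi'=H+c\eta.\]
Then $\Psi$ is even and $|\psi(c)|\le2|c|$. Apply \eqref{gb} to $\phi$ and $-\phi$, subtract, and integrate against $\eta$. By Sard's theorem and the coarea formula,
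\begin{equation}\label{first}
2\pi\int_0^\infty\eta N\,dc=\int_\Sigma\bigl(H(\phi)-\eta(\phi)\nabla^2\phi(\tau,\tau)\bigr)\,dA
=\int_\Sigma\bigl(\psi(\phi)-\eta(\phi)T_{\tau\tau}\bigr)\,dA.
\end{equation}
To estimate the integral of $\psi(\phi)$, define
\[\rho=\sqrt{\phi^2+|\nabla\phi|^2},\qquad W=\frac{\Psi(\rho)-\Psi(\phi)}{\rho^2-\phi^2}.\]
Since $\Psi(c)$ is a smooth function of $c^2$, with derivative at most $1$ in absolute value, $W$ extends smoothly to $\Sigma$ and $|W|\le1$. Off the critical set,
\[\langle\nabla\rho^2,\nabla\phi\rangle=2|\nabla\phi|^2T_{\nu\nu},\qquad
{\rm div}\,\frac{\nabla\phi}{|\nabla\phi|^2}=\frac{T_{\tau\tau}-T_{\nu\nu}}{|\nabla\phi|^2}.\]
Therefore
\[{\rm div}(W\nabla\phi)=W(T_{\tau\tau}-T_{\nu\nu})+\frac{\psi(\rho)}{\rho}\,T_{\nu\nu}-\psi(\phi).\]
Almost everywhere on the critical set we have $T=\phi g$ and $\rho=|\phi|$, and both sides vanish. The field $W\nabla\phi$ vanishes near $P$, so its divergence has integral zero. Together with \eqref{first} this gives
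\[2\pi\int_0^\infty\eta N\,dc=\int_\Sigma\Bigl(\bigl(W-\eta(\phi)\bigr)T_{\tau\tau}+\Bigl(\frac{\psi(\rho)}\rho-W\Bigr)T_{\nu\nu}\Bigr)dA.\]
The two coefficients are bounded by $2$ and $3$, and $|T_{\tau\tau}|+|T_{\nu\nu}|\le|T|$. Now take the supremum over $\eta$.\hf

Fix a triangulation of a spherical metric. Any function $\phi:V\to\R$ extends uniquely to a {\it piecewise linear} function on $\Sigma$, that is, a continuous function of the form $x\mapsto\langle s_\Delta,x\rangle$ on each developed triangle $\Delta$. It satisfies $\nabla^2\phi+\phi g=0$ inside the triangles. The sum of its two inward normal derivatives along an edge $e$ is a constant $w_e$. We put
\[M(\phi)=\sum_e|w_e|\,\ell_e.\]

\begin{lem}\label{lem:pl}
The following statements hold for a piecewise linear function $\phi$.

\nd{\rm (1)} $2\pi\sum_q\phi(q)\,d\Theta_q=\sum_ew_e\,d\ell_e$.

\nd{\rm (2)} $\phi$ is a uniform limit of test functions $\phi_k$ with $\phi_k(p_j)=\phi(p_j)$ and
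\[\limsup_{k\to\infty}\int_\Sigma|\nabla^2\phi_k+\phi_kg|\,dA\le M(\phi).\]
They differ from $\phi$ only in shrinking neighborhoods of $P$ and of the edges with $w_e\ne0$.
\end{lem}

\pf (1) Let a triangle have vertices $x_i\in S^2$, angles $\beta_i$ and sides $\ell_i$. Let $n_i$ be the inward unit normals to the planes of the sides. A frame carried around the boundary is rotated by $\ell_i$ about $n_i$ and by $\pi-\beta_i$ about $x_i$, and it returns to itself. Differentiating this relation gives $\sum x_i\,d\beta_i=\sum n_i\,d\ell_i$. Take the inner product with $s_\Delta$ and sum over the triangles.

(2) Near the interior of $e$, the function $\phi$ is a linear function plus $w_e\max(y,0)$, where $y$ is the sine of the signed distance to $e$. Outside the discs of radius $r/2$ about the vertices, replace $\max(y,0)$ by a smooth convex function $m(y)$ which equals it for $|y|>\delta$, with $\delta\ll r$. The resulting tensor is
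\[w_e\bigl(m''\,dy\otimes dy+(m-ym')g\bigr),\]
and its $L^1$ norm is at most $|w_e|\ell_e+o(1)$ as $\delta\to0$. Near each vertex $q$ which lies in $P$ or on an edge with $w_e\neq0$, pass to $\phi(q)+\zeta\cdot(\phi-\phi(q))$. Here $\zeta$ is a radial cutoff rising from $0$ to $1$ between the radii $r$ and $2r$. This adds terms of size $O(1/r)$ on a set of area $O(r^2)$. Let $\delta\to0$ and then $r\to0$.\hf

We regard $v\in\R^n$ as a vector in $\R^V$ which vanishes off $P$.

\begin{lem}\label{lem:dual}
Let $g\in\T(\alpha)$ be triangulated, and let $v$ be parallel to the face of $\alpha$. Then there is $\dot\ell\in\R^E$ with $d\Theta(\dot\ell)=v$ and $|\dot\ell_e|\le3\|v\|_\alpha\ell_e$ for all $e$. If $g$ is irreducible, then $d\Theta:\R^E\to\R^V$ is surjective.
\end{lem}

\pf For a test function $\phi$ and $c>0$, let $\ep_j(c)$ be $1$ if $\phi(p_j)>c$, $-1$ if $\phi(p_j)<-c$, and $0$ otherwise. Then $N(c)\in\ep(c)\cdot\alpha+\Z$. By \eqref{norm},
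\[\sum_jv_j\phi(p_j)=\int_0^\infty\ep(c)\cdot v\,dc\le\|v\|_\alpha\int_0^\infty|N(c)|\,dc.\]
Theorem \ref{thm:ineq} and Lemma \ref{lem:pl}(2) now give
\[2\pi\sum_jv_j\phi(p_j)\le3\|v\|_\alpha M(\phi)\qquad\text{for every }\phi\in\R^V.\]
By Lemma \ref{lem:pl}(1), this says that no linear functional separates $v$ from the image under $d\Theta$ of the box $|\dot\ell_e|\le3\|v\|_\alpha\ell_e$. So $v$ belongs to that image.

If $\sum\phi(q)\,d\Theta_q=0$, then all $w_e$ vanish. The vectors $s_\Delta$ of the developed triangles then coincide, and their common value is fixed by the monodromy. For an irreducible metric it is zero, so $\phi=0$.\hf

\section{Reducible metrics}

At a reducible metric the variation in Lemma \ref{lem:dual} need not be tangent to an actual deformation. We use the character 1-form instead. In this section $F$ is a face of positive dimension, $v$ is parallel to $F$, and $g$ is a reducible metric with angle vector $\alpha\in F$. Some $\alpha_j$ is not an integer, and we may suppose that this holds for $\alpha_n$.

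\begin{lem}\label{lem:red}
For small $|t|$ there are reducible metrics $g_t\in\T(\alpha+tv)$ with $g_0=g$, and homeomorphisms $h_t:(\Sigma,g)\to(\Sigma,g_t)$ with Lipschitz constant at most $1+|t|\,\|v\|_\alpha$. The monodromy of $g_t$ and the developed image of each point $h_t(q)$ depend smoothly on $t$.
\end{lem}

\pf Choose a developing map $f$ with monodromy in ${\rm U}(1)$, and let $\omega=df/f$. We recall the following from \cite{CWWX}. The poles of $\omega$ are simple, and they form the set $Q$ on which $|f|$ is $0$ or $\infty$. The residue at $q\in Q$ is $\sigma_q\alpha_q$, where $2\pi\alpha_q$ is the angle at $q$, and $\sigma_q$ is $1$ or $-1$ in the two respective cases. All angles outside $Q$ are multiples of $2\pi$. So $v_j=0$ for $p_j\notin Q$. Put $v_q=0$ for $q\in Q\setminus P$.

The gradient lines of $|f|$ develop to meridians. Remove the finitely many which end at zeros of $\omega$, and one further line. What remains is a finite union of lunes. The $k$-th lune has angle $2\pi b_k$ and vertices $q_k^+,q_k^-\in Q$, at which $\sigma$ equals $1$ and $-1$. Also $\alpha_q$ is the sum of the $b_k$ over the lunes with vertex $q$.

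For $U\subset Q$ we obtain from \eqref{norm}
\[\Bigl|\sum_{q\in U}\sigma_qv_q\Bigr|\le\|v\|_\alpha\Bigl|\sum_{q\in U}\sigma_q\alpha_q\Bigr|\le\|v\|_\alpha{\sum_k}'\,b_k,\]
where the last sum runs over the lunes with exactly one vertex in $U$. In particular, the left side vanishes for $U=Q$. Given $u:Q\to\R$, take $U=\{u>c\}$ and integrate in $c$. This yields
\[\sum_q\sigma_qv_qu(q)\le\|v\|_\alpha\sum_kb_k\,|u(q_k^+)-u(q_k^-)|.\]
By the separation argument of Lemma \ref{lem:dual}, there are numbers $\dot b_k$ with $|\dot b_k|\le\|v\|_\alpha b_k$ whose sum over the lunes at each $q$ is $v_q$.

Replace $b_k$ by $b_k+t\dot b_k$ and glue the sides of the lunes as before. This gives $g_t$. In each lune let $h_t$ preserve the latitude and multiply the longitude by $1+t\dot b_k/b_k$.\hf

Let $\T_F$ be the set of metrics with angle vector in $F$, and $\T_F^{\rm red}$ the closed subset of reducible ones.

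\begin{lem}\label{lem:mb}
In a chart at $g$, the set $\T_F^{\rm red}$ is a submanifold. Any vector tangent to it with $d\alpha=v$ extends near $g$ to a vector field on $\T_F$ which satisfies $d\alpha=v$ and is tangent to $\T_F^{\rm red}$.
\end{lem}

\pf We work in $X$, with $\alpha$ restricted to $F$. Let $\Pi'$ be the product $\Pi$ without its last factor. Near $z(g,f)$ it is a nontrivial rotation. So $\Pi'=R(x,-2\pi\beta)$, with smooth functions $x$ and $\beta$ close to $x_n$ and $\alpha_n$. The equation $\Pi=I$ means that $x_n=x$ and that $u:=\beta-\alpha_n$ vanishes. We eliminate $x_n$, and call the $A_k$, the $B_k$ and the $R_j=R(x_j,2\pi\alpha_j)$ with $j<n$ the {\it generators}.

Let $L$ be the set of nearby points at which the generators have a common fixed vector. It is a submanifold which submerses onto $F$. Indeed, it is parametrized by the axis $x$, the rotation angles of the $A_k$ and $B_k$, the $x_j$ with $\alpha_j\in\Z$, and $\alpha$; the other $x_j$ equal $\pm x$. On $L$ the function $u$ has the form $\ep\cdot\alpha+m$. It vanishes at one point of the face $F$, and hence on all of $L$.

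We claim that
\begin{equation}\label{mb}
du=0\ \text{ on }L,\qquad\dist(\cdot\,,L)\le C|du|\ \text{ near }L.
\end{equation}
For variations fixing $\alpha$ we have $-2\pi\,du=\langle d\Pi'\,\Pi'^{-1},x\rangle$. Write $\Pi'=G_1G_2\cdots$, where each $G_i$ is a commutator or some $R_j$, and put $y_i=(G_1\cdots G_{i-1})^{-1}x$. A variation of $G_i$ contributes $\langle dG_i\,G_i^{-1},y_i\rangle$. If $G_i=R_j$, an infinitesimal rotation $\xi$ of $x_j$ gives $dG_i\,G_i^{-1}=(1-R_j)\xi$. If $G_i=[A,B]$, the variations $dA\,A^{-1}=\xi$ and $dB\,B^{-1}=\xi$ give
\[(1-ABA^{-1})\xi\qquad\text{and}\qquad A(1-BA^{-1}B^{-1})\xi.\]
On $L$ all these vectors are orthogonal to $y_i=x$. Since $u|_L=0$ and $L$ submerses onto $F$, we get $du=0$ on $L$.

In general, the same formulas show that $R_j$ moves $y_i$ by $O(|du|)$. For a commutator they show that $B$ and $BA^{-1}B^{-1}$ move $A^{-1}y_i$ by $O(|du|)$, and hence that $A$ and $B$ move $y_i$ by $O(|du|)$. By induction on $i$, $y_i=x+O(|du|)$ and every generator moves $x$ by $O(|du|)$. We can therefore reach $L$ by changing the $A_k$, the $B_k$ and the $x_j$ with $\alpha_j\notin\Z$ by $O(|du|)$. This proves \eqref{mb}.

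Thus $L$ is a nondegenerate critical manifold of $u$. All these objects are $\SO$-invariant, so the same is true in a slice. Apply the Morse--Bott lemma in a tubular neighborhood of $L$ along whose fibers $\alpha$ is constant. We obtain coordinates $(s,s')$ in which $L=\{s'=0\}$, $u$ is a fixed quadratic form in $s'$, and $\alpha$ is part of $s$. Extend the given vector as a constant field in the $s$-directions.\hf

\section{Proof of Theorem \ref{thm:main}}

Let $F$ be the face of $\alpha$ and $\alpha'$. We may assume $v=\alpha'-\alpha\ne0$. Take $a\in(0,1)$ smaller than all entries of $\alpha$ and $\alpha'$. Let $Z\subset\T_F$ consist of the metrics whose angle vector $\beta$ has all entries greater than $a$. We use good triangulations, so that the constant $C_0$ in \eqref{lip} depends only on $a$.

We first show that {\it near each $g\in Z$ there is a vector field with $d\beta=v$, tangent to the reducible locus, whose speed is at most $4C_0\|v\|_\beta$.} Note that $\|v\|_\beta$ is positive and continuous on $F$.

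{\it Case 1}\quad Suppose that $g$ is irreducible, and take a neighborhood containing no reducible metric. By Lemma \ref{lem:dual}, $\Theta$ is a submersion. So the vector $\dot\ell$ of that lemma extends to a smooth field on an open subset of $\R^E$, with $d\Theta(\dot\ell)=v$ and $|\dot\ell_e|\le4\|v\|_\beta\,\ell_e$ over $Z$. To a point $z$ of a chart assign the velocity, in the chart, of the trajectory starting at $\ell(z,y)$, where $y$ is fixed. This is a vector field on $Z$, and \eqref{lip} bounds its speed.

{\it Case 2}\quad Suppose that $g$ is reducible. Let $g_t$ and $h_t$ be as in Lemma \ref{lem:red}, and rotate the developing maps so that the curve lies in the chart. Let $\ell_e(t)$ be the distance between the developed endpoints of $h_t(e)$. It is smooth in $t$ and at most $(1+|t|\,\|v\|_\beta)\ell_e$ for both signs of $t$. Hence $|\ell_e'(0)|\le\|v\|_\beta\,\ell_e$. Extend the velocity of $g_t$ to a field $\xi$ by Lemma \ref{lem:mb}. Since $\xi\ne0$, we can choose the points $y_q$ in the proof of Lemma \ref{lem:chart} as smooth functions of $z$ which agree along $g_t$ with the developed images of the $h_t(q)$. By continuity, $|\xi\log\ell_e(z,y(z))|\le4\|v\|_\beta$ near $g$. Again \eqref{lip} bounds the speed.

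Lemma \ref{lem:patch} now gives a $\Gamma$-invariant vector field on $Z$ with the same three properties. A trajectory starting in $\T(\alpha)$ has angle vector $\alpha+tv$ at time $t$. Its length up to any time $t\le1$ is at most $4C_0\int_0^1\|v\|_{\alpha+sv}\,ds$. Hence $\sys$ is bounded below along it. By Lemmata \ref{lem:compact} and \ref{lem:patch} the trajectory exists up to time $1$. The same argument applies to backward trajectories from $\T(\alpha')$.

So the time-one map $\Phi$ is an equivariant homeomorphism, and it satisfies (3). The flow preserves the reducible locus in both directions, which gives (2). Finally, carry out the construction for each vector in a basis of the directions of $F$. Composing the resulting flows trivializes $\T_F$ over a neighborhood of $\alpha$ in $F$.\hf

\begin{cor}
For each $n$ there is an integer $N$, independent of the genus, such that every $\M(\alpha)$ is homeomorphic to some $\M(\alpha')$ with $N\alpha'\in\Z^n$. For given $\gamma$ and $n$, the angle vectors in $(0,R]^n$ give $O(R^n)$ homeomorphism types as $R\to\infty$. The same statements hold for the subspaces of reducible and of irreducible metrics.
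\end{cor}

\pf Up to translation by $\Z^n$ there are finitely many faces. Each is bounded and contains a rational point.\hf

\nd{\bf Remark 5.1.} By equivariance, $\Phi$ matches the fixed sets of every subgroup of $\Gamma$. Take $\gamma=0$ and the reflection in a circle through $p_1,\dots,p_n$. We find that the space of spherical $n$-gons with successive angles $\pi\alpha_1,\dots,\pi\alpha_n$ also depends, up to homeomorphism, only on the face of $\alpha$.

\section{Proof of Theorems \ref{thm:flat} and \ref{thm:one}}

Here we have to reach a wall or cross one. We give up the Lipschitz bound and control only the shortest saddle connections.

Consider a metric of curvature $\kappa\ge0$ with $\kappa\,\sys^2\le1$. Let $K$ be the union of $P$ and the shortest saddle connections. The open discs of radius $\sys/2$ about the $p_j$ are embedded and disjoint. Hence these saddle connections are simple and have disjoint interiors. Choose a triangulation containing $K$ in its 1-skeleton, and let $E_0$ be the set of edges in $K$.

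Call a tangent vector {\it $C$-controlled} if it changes the logarithm of the length of each shortest saddle connection at a rate less than $C$ in absolute value. By the first variation formula, this holds if $|\dot\ell_e|<C\ell_e$ for $e\in E_0$. The condition is convex and $\Gamma$-invariant. It is also open, because the shortest saddle connections of nearby metrics are deformations of those in $K$. So Lemma \ref{lem:patch} preserves it. Along a $C$-controlled field, $\sys$ stays bounded below on bounded time intervals.\\

\nd{\bf Proof of Theorem \ref{thm:flat}}\quad Let $v$ be the positive multiple of $\alpha-\alpha^0$ with $2\pi\sum v_j=1$. For small $|\kappa|$, let $Z_\kappa$ be the space of isotopy classes of metrics of area $1$, curvature $\kappa$ and angle vector $\alpha^0+\kappa v$. For $\kappa>0$, rescaling identifies $Z_\kappa$ with $\T(\alpha^0+\kappa v)$, and $\alpha^0+\kappa v$ lies in the face of $\alpha$. By \cite{Tr86}, $Z_0$ is equivariantly homeomorphic to $\T_{\gamma,n}$. In view of Theorem \ref{thm:main}, it is enough to identify $Z_0$ with $Z_{\kappa_0}$ for one small $\kappa_0>0$. Below, the constants depend only on $\alpha^0$ and $v$.

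The metrics $4|dw|^2/(1+\kappa|w|^2)^2$ and their isometry groups form smooth families. With these in place of $S^2$ and $\SO$, and with $\kappa$ as an extra coordinate, Lemmata \ref{lem:chart} and \ref{lem:patch} and their proofs apply to $Z=\bigcup_\kappa Z_\kappa$. Take $g\in Z_\kappa$ with $0\le\kappa\le\kappa_0$. As the area is $1$, $\sys(g)$ is bounded above. So for small $\kappa_0$ we can triangulate $g$ as explained above.

{\it Step 1: the variation formula.} The angles $\Theta_q$ and the area $A$ are smooth functions of $(\ell,\kappa)$. Given $\phi\in\R^V$ and $b\in\R$, extend $\phi$ to each triangle by solving
\[\nabla^2\phi+\lambda g=0,\qquad\lambda=\kappa\phi+b,\]
and define $w_e$ and $M=M(\phi)$ as before. Integrating $\Delta\phi$ gives $\sum w_e\ell_e=2\int\lambda$. We claim that
\begin{equation}\label{var}
2\pi\sum_q\phi(q)\,d\Theta_q+b\,dA=\sum_ew_e\,d\ell_e+\Bigl(\int_\Sigma\phi\Bigr)d\kappa.
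\end{equation}
For $\kappa>0$, apply Lemma \ref{lem:pl}(1) to the function $\phi+b/\kappa$ and the lengths $\sqrt\kappa\,\ell_e$. Then subtract $b/\kappa$ times the Gauss--Bonnet identity $2\pi\sum d\Theta_q=d(\kappa A)$. This gives \eqref{var}, and the case $\kappa=0$ follows by continuity.

{\it Step 2: if $w_e=0$ for $e\notin E_0$, then $\osc\phi:=\max\phi-\min\phi\le CM$.} Put $\Lambda=\max|\lambda|$. Then
\begin{equation}\label{lam}
\Lambda\le M/2+\kappa\,\osc\phi.
\end{equation}
We bound $|\chi_D(\{\phi>c\})|$ from below for most regular values $c$ in the range of $\phi$.

Suppose first that $\min_P\phi<c<\max_P\phi$. Then $\{\phi>c\}$ contains a nonempty proper subset of $P$. By the hypothesis on $\alpha^0$, $|\chi_D|\ge\delta$ for a fixed $\delta\in(0,1/2)$, provided $\kappa_0$ is small.

Suppose next that $c>\max_K\phi$. On $\Sigma\setminus K$ the function $\phi$ is smooth, with Hessian $-\lambda g$. A degenerate critical point would force it to be constant on a component of $\Sigma\setminus K$, and so equal there to a value taken on $K$. Hence all critical points in $\{\phi>c\}$ are nondegenerate extrema, and $\chi_D\ge1$ by the Poincar\'e--Hopf theorem. If $c<\min_K\phi$, the same argument applied to $\{\phi<c\}$ gives $\chi_D(\{\phi>c\})\le\kappa/2\pi-1$.

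Along each saddle connection in $K$ we have $\phi''=-\lambda$. So the remaining values of $c$ fill a set of measure at most $\sys^2\Lambda$.

Now smooth $\phi$ near $K$ as in Lemma \ref{lem:pl}(2), integrate the absolute value of \eqref{gb} over the range of $\phi$, and pass to the limit. We obtain
\[2\pi\delta\,(\osc\phi-\sys^2\Lambda)\le\kappa\,\osc\phi+2\Lambda+M.\]
Together with \eqref{lam}, this proves Step 2 when $\kappa_0$ is small.

{\it Step 3: the vector field.} Since $2\pi\sum v_j=1=A$, Step 2 gives
\[\Bigl|2\pi\sum_jv_j\phi(p_j)-\int_\Sigma\phi\Bigr|\le C_1M\]
whenever $w_e=0$ off $E_0$. By \eqref{var} and separation, there is a variation $(\dot\ell,\dot\kappa)$ with
\[\dot\kappa=1,\qquad\dot\Theta=v,\qquad\dot A=0,\qquad|\dot\ell_e|\le C_1\ell_e\quad(e\in E_0).\]
Moreover, $A$ and the $\Theta_q$ with $q\ne p_1$ have independent differentials in $\ell$. Indeed, a relation among them is a pair $(\phi,b)$ with $\phi(p_1)=0$ and $M=0$, and it is trivial by Step 2 and \eqref{lam}. The remaining angle $\Theta_{p_1}$ is determined by the Gauss--Bonnet formula. Hence the pairs $(\ell,\kappa)$ which describe metrics in $Z$ form a manifold, and our variation is tangent to it. As in Case 1 of Section 5, it extends to a local vector field on $Z$ with $d\kappa=1$, and this field is $(C_1+1)$-controlled.

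Patch these fields by Lemma \ref{lem:patch}. By Lemma \ref{lem:compact}, the trajectories exist in both directions while $0\le\kappa\le\kappa_0$. The flow is the required homeomorphism $Z_0\to Z_{\kappa_0}$.\hf

\nd{\bf Proof of Theorem \ref{thm:one}}\quad Let $\alpha$ range over a bounded open interval whose distance from $0$ and from the odd integers is at least $\delta>0$. All metrics concerned are irreducible. Otherwise a character 1-form would have equally many poles of residue $1$ and $-1$, and a single zero, of order $\alpha-1$; so $\alpha$ would be odd. Thus $\Theta$ is a submersion by Lemma \ref{lem:dual}.

Near a metric with $\sys>1$ we take any vector field with $d\alpha=1$. Suppose $\sys\le1$, and let $\phi$ be piecewise linear with $w_e=0$ off $E_0$ and $\phi(p_1)>0$. On a loop in $K$, of length $l$, we have
\[\phi(s)=\phi(p_1)\,\frac{\cos(s-l/2)}{\cos(l/2)}\ge\phi(p_1).\]
On each component of $\Sigma\setminus K$ the function $\phi^2+|\nabla\phi|^2$ is constant, and therefore at least $\phi(p_1)^2$. So for $0<c<\phi(p_1)$ the set $\{|\phi|\le c\}$ avoids $K$ and contains no critical point. It is a union of annuli. Consequently
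\[\chi(\{\phi>c\})+\chi(\{\phi<-c\})=\chi(\Sigma),\]
which is even, and $N(c)\in\alpha-1+2\Z$. Theorem \ref{thm:ineq} and Lemma \ref{lem:pl}(2) give $2\pi\delta\,\phi(p_1)\le3M(\phi)$.

By separation there is a variation with $d\alpha=1$, keeping the other $\Theta_q$ fixed, such that $|\dot\ell_e|\le3\ell_e/\delta$ on $E_0$. Extending and patching as before, we obtain an invariant field with $d\alpha=1$ which is $4/\delta$-controlled wherever $\sys\le1$. By Lemma \ref{lem:compact} its flow identifies all the $\T(\alpha)$ in the interval. The last assertion follows from Theorem \ref{thm:flat} with $\alpha^0=2\gamma-1$.\hf

\section{Discussions}

Bubbling in a fixed conformal class requires a relation $\sum_{j=1}^n\pm\alpha_j\in\Z$ which involves all the angles \cite{MP19}. The topology of $\M(\alpha)$ can change where no such relation holds.

\begin{exam}\label{exam}
Let $\gamma=0$ and $\alpha_\delta=(1+\delta,\frac94,\frac12,\frac12)$, with $\delta\ge0$ small. No sum $\sum_{j=1}^4\pm\alpha_j$ is an integer. So all metrics are irreducible and $\M(\alpha_\delta)$ is a surface. There is exactly one metric with angle vector $(\frac94,\frac12,\frac12)$ \cite{Er04}. Hence $\M(\alpha_0)$ is a sphere with three punctures, and it is connected. We show that $\M(\alpha_\delta)$ is disconnected for small $\delta>0$.

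For $0<r<\pi$, take the isosceles triangle with legs $r$ and apex angle $2\pi\delta$. Its base $l$ and its base angle $\psi$ satisfy
\[\sin(l/2)=\sin r\,\sin\pi\delta,\qquad\cot\psi=\cos r\,\tan\pi\delta.\]
Glue its legs to the two sides of a slit of length $r$ in a round sphere. We get a disc with a conical point of angle $2\pi(1+\delta)$, bounded by a geodesic loop of length $l$ with corner angle $2\pi+2\psi$.

Next take the double of the triangle with angles $\pi t,\frac\pi2,\frac\pi2$, where $t$ is near $\frac14$. Cut off the first vertex along a geodesic loop of length $l$. The corner of this loop may lie in any direction from the vertex. The remaining disc has corner angle $\pi+2\pi t+O(l^2)$, where the error is smooth in $t$ and $l$. So there is a unique $t$ near $\frac14$, continuous in $r$, for which the two corner angles add up to $2\pi\cdot\frac94$.

Gluing the two discs gives a continuous, locally injective map $(0,\pi)\times S^1\to\M(\alpha_\delta)$. Its image is open by invariance of domain. It is closed because $\sys\le l\to0$ as $r$ tends to $0$ or $\pi$. Thus it is a component, and $\sys\le2\pi\delta$ on it. On the other hand, by Lemma \ref{lem:dual} a fixed metric in $\M(\alpha_0)$ deforms into $\M(\alpha_\delta)$ with $\sys$ bounded below as $\delta\to0$. So there is a second component.
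\end{exam}

Theorem \ref{thm:main} reduces the topology of all the spaces $\M(\alpha)$ to a discrete list of cases, but it does not compute them. We end with three questions.\\

\nd{\bf Question 1.} Across which walls does the topology really change, and by what surgery?\\

\nd{\bf Question 2.} For $n\ge2$, which faces in Troyanov's range \eqref{tro}, besides those of Theorem \ref{thm:flat} and of \cite{LT92}, have $\M(\alpha)\cong\M_{\gamma,n}$?\\

\nd{\bf Question 3.} Suppose that every pointed Riemann surface of genus $\gamma$ carries a spherical metric with angle vector $\alpha$. By Theorem \ref{thm:main}, the same holds up to a bounded Teichm\"uller distance for each $\alpha'$ in the face of $\alpha$. Does it hold exactly?

\end{document}
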